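\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fx}{\mathfrak x}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cInd}{\mathrm{c}\textrm{-}\mathrm{Ind}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}
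\DeclareMathOperator{\gr}{gr}

\begin{document}

\title[Non-vanishing of Scholze's functor]{On the non-vanishing of Scholze's functor for supersingular representations of $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be any finite extension of $\Q_p$ and let $n$ be prime to $p$. We prove that Scholze's mod $p$ Jacquet-Langlands functor is nonzero on every supersingular representation of $\GL_n(L)$ which is a subquotient of the reduction of a Banach representation, or of a family of such, with an infinitesimal character. This covers the supersingular constituents of the usual mod $p$ Hecke eigenspaces. No genericity condition is needed. For all $p$ we also prove that the functor is nonzero on every admissible unitary Banach representation which has an infinitesimal character, regular or not, and whose reduction has a supersingular subquotient.
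\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $p$ be a prime, $L$ a finite extension of $\Q_p$ and $G=\GL_n(L)$ with $n\geq2$. Let $D$ be the division algebra of invariant $1/n$ over $L$. The Lubin-Tate space of infinite level is a $G$-torsor over $\bP^{n-1}_{\C_p}$, so a smooth $p$-torsion representation $\pi$ of $G$ defines a sheaf $\cF_\pi$ on projective space. Scholze \cite{Sch} proved that, for admissible $\pi$, the groups
\[\cS^i(\pi)=H^i_{\mathrm{\acute et}}(\bP^{n-1}_{\C_p},\cF_\pi)\]
are admissible representations of $D^\times$ with a commuting Galois action. This construction is the main candidate for a mod $p$ Jacquet-Langlands correspondence. The first question it raises is whether it takes a nonzero value on a given irreducible $\pi$. For supersingular $\pi$ one cannot hope to decide this by computation, since outside $\GL_2(\Q_p)$ these representations are not classified.

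The supersingular representations relevant to the Langlands correspondence are the constituents of Hecke eigenspaces. To fix ideas, let $M_\infty$ be the patched module of \cite{CEG} attached to a representation $\overline r:\mathrm{Gal}(\overline L/L)\to\GL_n(\F)$, let $\fm_\infty$ be the maximal ideal of the patched ring, and put
\[\pi(\overline r)=(M_\infty/\fm_\infty)^\vee.\]
This is an eigenspace of mod $p$ automorphic forms on a definite unitary group. By \cite{DPS1}, the family $M_\infty$ has an infinitesimal character. We call a representation \emph{quasi-simple} if it is a subquotient of the special fibre of a family with an infinitesimal character (Definition \ref{def:qs}). Thus all subquotients of $\pi(\overline r)$ are quasi-simple. So are the subquotients of the reduction of any admissible unitary Banach representation with an infinitesimal character.

Our main result is the following.

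\begin{theorem}\label{thm:1}
Assume $p\nmid n$. Let $\pi$ be a quasi-simple representation of $G$ which has a supersingular irreducible subquotient. Then $\cS^i(\pi)\neq0$ for some $i$. In particular, this holds for every supersingular irreducible subquotient of $\pi(\overline r)$.
\end{theorem}

There is no condition on the ramification of $L$, on $\overline r$, or on the Serre weights of $\pi$. For a unitary Banach representation $\Pi$, let $\check\cS^i(\Pi)$ be the corresponding Banach representation of $D^\times$, as in \cite{Pa}. In this setting the condition on $p$ disappears.

\begin{theorem}\label{thm:2}
Let $\Pi$ be an admissible unitary Banach representation of $G$ with an infinitesimal character. If the reduction of $\Pi$ has a supersingular irreducible subquotient, then $\check\cS^i(\Pi)\neq0$ for some $i$.
\end{theorem}

For $\GL_2(\Q_p)$, non-vanishing theorems were proved by Pa\v{s}k\=unas \cite{Pa} and Hansen-Mann \cite{HM} for principal series, by Hu-Wang \cite{HW} for generic supersingular representations, and by Dospinescu-Pa\v{s}k\=unas-Schraen \cite{DPS2} for Banach representations. All of them rest on local-global compatibility and on the $p$-adic Langlands correspondence for $\GL_2(\Q_p)$. In general, local-global compatibility gives information on a whole eigenspace and not on its individual constituents. For arbitrary $n$, Hansen and Mann prove that a Cohen-Macaulay $\pi$ is either killed by every $\cS^i$, or satisfies $\max_i\dim\cS^i(\pi)\geq\dim\pi-(2n-2)$, where $\dim$ is the Gelfand-Kirillov dimension. Theorem \ref{thm:1} rules out the first alternative for the representations it covers.

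Our proof is local and has two parts. Let $C^\bullet$ be the complex of locally constant cochains on the Tits building of $G$. We first show that if all $\cS^i(\pi)$ vanish, then multiplication by $n$ on $\pi$ factors through $\pi\to\pi\otimes C^\bullet$ in the derived category. The reason is that the Euler class of $\bP^{n-1}$ then acts by zero on $\cF_\pi$. Under the isomorphism between the Lubin-Tate and Drinfeld towers, it becomes the restriction to Drinfeld's space of a class of degree $\pm n$. The idea comes from the maps $1\to V^\vee\otimes V\to1$ between Hecke operators in \cite{FS}. We describe the boundary of Drinfeld's space by Orlik's fundamental complex \cite{Or}.

The terms of $\pi\otimes C^\bullet$ are induced from parabolic subgroups, but the unipotent radicals act nontrivially on the inducing representations. So such a factorization does not visibly contradict supersingularity. The second and longer part of the proof removes this difficulty. Let $\cR_P$ be the derived right adjoint of induction from smooth representations of $P$ itself, as opposed to its Levi quotient.

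\begin{theorem}\label{thm:3}
Let $\pi$ be quasi-simple, let $P$ be a parabolic subgroup with $r+1$ blocks, and let $j<r[L:\Q_p]$. Then $H^j(\cR_P\pi)$ has a finite filtration such that each graded piece is trivial under the unipotent radical of some maximal parabolic subgroup containing $P$.
\end{theorem}

To prove this, we turn the equations of the nilpotent cone into monomial relations on graded Iwasawa modules. Symbols of central elements have been used to bound Gelfand-Kirillov dimensions in \cite{AW}, \cite{DPS2} and \cite{So}. Here we need the relations for a continuous family of filtrations, in the spirit of \cite{BG}. We then approximate a closed subgroup of $P$ by compact open subgroups of $G$, as Rodier \cite{Ro} does for Whittaker models. The essential point is to keep the exponents of annihilation uniform.

The method does not determine the degree $i$ or the Galois action. It also says nothing about representations without supersingular subquotients.

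In \S\ref{sec:iw} we establish the monomial relations. In \S\ref{sec:alg} we prove two results of algebra, and in \S\ref{sec:adj} we combine these to prove Theorem \ref{thm:3}. The geometric argument is in \S\ref{sec:geo}, which is independent of the preceding sections. Theorems \ref{thm:1} and \ref{thm:2} are proved in \S\ref{sec:app}.

\subsection{Notation}

Put $d=[L:\Q_p]$. Let $E$ be a finite extension of $\Q_p$ containing all conjugates of $L$, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\F$. We normalize $v(p)=1$. Smooth representations are over $\F$ unless we say otherwise, and $(-)^\vee$ is the Pontryagin dual. An irreducible admissible representation is supersingular if and only if it is not a subquotient of the parabolic induction of an irreducible admissible representation of a proper Levi subgroup (\cite{Her}, \cite{HV}).

Put $K_b=1+p^bM_n(\cO_L)$. A root is a pair $\beta=(i,j)$ with $i\ne j$; we write $E_\beta$ for the elementary matrix and $U_\beta$ for the root group. For a nonempty $I\subset\{1,\dots,n-1\}$, let $P_I$ be the upper triangular stabilizer of the standard subspaces whose dimensions lie in $I$. Let $N_k$ be the unipotent radical of $P_k=P_{\{k\}}$. The complex $C^\bullet$ has terms
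\[C^j=\bigoplus_{|I|=j+1}C^\infty(G/P_I,\cO),\qquad 0\le j\le n-2,\]
and the constants give a map $\cO\to C^\bullet$.

\section{Iwasawa modules with an infinitesimal character}\label{sec:iw}

\subsection{Quasi-simple representations}

We identify $\cO[\![\Z_p^g]\!]$ with $\cO[\![t]\!]=\cO[\![t_1,\dots,t_g]\!]$. We write $D(-,E)$ for the locally analytic distribution algebra. For a compact group it is flat over the Iwasawa algebra \cite[Thm.~5.2]{ST}.

\begin{definition}\label{def:qs}
An admissible smooth representation $\pi$ of $G$ is quasi-simple if there are a compact open subgroup $K$, an integer $g\geq0$, an embedding $\sigma:L\to E$, and a finitely generated $\varpi$-torsion-free $\cO[\![\Z_p^g\times K]\!]$-module $M$ such that:
\begin{enumerate}
\item[(a)] every element of the centre of $U(\mathfrak{gl}_n(L)\otimes_{L,\sigma}E)$ acts on the base change of $M$ to $D(\Z_p^g\times K,E)$ as an element of $D(\Z_p^g,E)$;
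\item[(b)] $\pi^\vee$ is an $\F[\![K]\!]$-subquotient of $M/(\varpi,t)M$.
\end{enumerate}
\end{definition}

\begin{remark}\label{rem:qs}
The condition passes to subquotients. It holds, with $g=0$, for the reduction of an admissible unitary Banach representation with an infinitesimal character.

Now let $M$ be a patched module, or the completed homology of a definite unitary group localized at a non-Eisenstein ideal, in the settings of \cite{DPS1}. Let $R$ be the patched ring or the Hecke algebra. It is proved there that the centre of the enveloping algebra acts on $(R^{\rm rig}\widehat\otimes D(K,E))\otimes_{R[\![K]\!]}M$ through a homomorphism to the ring $R^{\rm rig}$ of functions on the generic fibre of $\mathrm{Spf}\,R$. A presentation $\cO[\![t]\!]\twoheadrightarrow R$ turns this into (a). So the corresponding mod $p$ eigenspaces are quasi-simple.
\end{remark}

\subsection{Graded group algebras}

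Call an integer matrix $\ell=(\ell_{ij})$ \emph{$s$-deep}, where $s\geq2$, if $2\min\ell_{ij}\geq\max\ell_{ij}+s$. For such $\ell$ put
\[\mathfrak h=\bigoplus_{i,j}p^{\ell_{ij}}\cO_LE_{ij},\qquad H_m=1+p^m\mathfrak h,\qquad H=H_0.\]
The group $H$ is uniform, $H_m=H^{p^m}$ and $[H,H]\subset H_s$. It is the ordered product of the $n^2$ subgroups $H_{ij}=1+p^{\ell_{ij}}\cO_LE_{ij}\cong\Z_p^d$. Choose $d$ generators of the augmentation ideal of each $\cO[\![H_{ij}]\!]$, and call them \emph{coordinates}. The ordered monomials in the coordinates $b$ form a topological basis of $\Lambda=\F[\![H]\!]$.

A \emph{weight} is a positive real function $\omega$ on the coordinates such that $2\max\omega<p^s\min\omega$. Commutators lie in the $p^s$-th power of the maximal ideal, so reordering a word only produces terms of larger weight. Hence the least weight of a monomial occurring in an element defines a valuation on $\Lambda$, with graded ring $\gr_\omega\Lambda=\F[b]$. The image of an element in the graded ring is its \emph{symbol}.

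A monomial $\mu$ is \emph{$\omega$-nilpotent} on a finitely generated $\Lambda$-module if it acts nilpotently on the graded module of a good filtration. As usual, this does not depend on the filtration, and it passes to subquotients and finite sums. It is equivalent to asking that every element be killed by some $\lambda\in\Lambda$ whose symbol is a power of $\mu$.

In the same way, $\widetilde\Lambda=\cO[\![t]\!][\![H]\!]$ has a valuation with
\begin{equation}\label{eq:val}
v(p)=1,\qquad v(t_i)=\eta,\qquad v(b)=\epsilon\,\omega(b),
\end{equation}
for any $\eta>0$ and any small $\epsilon>0$. Its graded ring is $\F[\overline\varpi,t,b]$. The algebra $D(\Z_p^g\times H,E)$ maps to the completion of $\widetilde\Lambda[1/p]$.

Fix a multiplicative well-ordering of the monomials. The \emph{leading monomial} of an element which is nonzero modulo $\varpi$ is the least monomial in its reduction. A \emph{standard basis} of a left ideal is a finite subset whose leading monomials generate, under divisibility, those of the ideal. One exists by Dickson's lemma.

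\begin{lemma}\label{lem:std}
Let $\fa$ be a left ideal of $\Lambda$, or a left ideal of $\widetilde\Lambda$ with $\varpi$-torsion-free quotient, and let $(\lambda_i)$ be a standard basis. Suppose that, for one of the valuations above, the symbol of each $\lambda_i$ does not involve $\overline\varpi$ and contains the leading monomial of $\lambda_i$. Then these symbols generate $\gr\fa$.
\end{lemma}

\begin{proof}
Let $\lambda\in\fa$. Divide by the symbols one degree at a time. This gives $\lambda=\sum g_i\lambda_i+\rho$, where $v(g_i\lambda_i)\geq v(\lambda)$ and no monomial of $\rho$ is divisible by the leading monomial of any $\lambda_i$. If $\rho\neq0$, remove the largest possible power of $\varpi$. We get an element of $\fa$ whose leading monomial contradicts the definition of a standard basis.
\end{proof}

\subsection{Monomial relations}

Let $\mathcal I\subset\Q[x_{ij}]$ be the ideal generated by the nonconstant coefficients of the characteristic polynomial of $(x_{ij})$.

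\begin{proposition}\label{prop:nil}
Let $\pi$ be quasi-simple and let $q\geq1$. Let $F=\sum c_\nu x^\nu\in\mathcal I$ be homogeneous with integer coefficients. Let $x^{\nu_0}$ be a monomial of $F$ whose variables are indexed by a set $B$ of roots. The following holds for all large $s$.

Suppose that $\ell$ is $s$-deep, that $H\subset K$, and that $\ell\cdot\nu_0\geq\ell\cdot\nu+s$ for the other monomials of $F$. Let $\omega$ take values in $[1,q]$, with a constant value $\omega_{ij}$ on the coordinates of each $H_{ij}$. Then every monomial containing a coordinate of each $H_\beta$, $\beta\in B$, is $\omega$-nilpotent on $\pi^\vee$.
\end{proposition}

\begin{proof}
Since $\omega$ is constant on each $H_{ij}$, the assertion does not depend on the choice of coordinates.

\emph{Step 1: choice of coordinates.} Let $L_0\subset L$ be the maximal unramified subfield, $f$ its degree and $\varphi$ its Frobenius. For $a\in\cO_{L_0}$ consider
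\[\exp\Big(\sum_{\tau:L_0\to E}\tau(a)\sum_{j\geq0}p^{-j}b_{\tau\varphi^{-j}}^{p^j}\Big)=\prod_\tau\exp\Big(\sum_{j\geq0}\tau\varphi^j(a)\,p^{-j}b_\tau^{p^j}\Big).\]
This series is integral by Dwork's lemma. Its linear term shows that it defines an isomorphism $\cO[\![\cO_{L_0}]\!]\cong\cO[\![b_\tau]\!]$. Apply this to each summand of $H_\beta\cong\cO_L=\bigoplus_{i<d/f}\varpi_L^i\cO_{L_0}$, where $\varpi_L$ is a uniformizer. We get coordinates $b_{i,\tau}$ on $H_\beta$.

Let $e_{ij}$ be the $\sigma$-component of $p^{\ell_{ij}}E_{ij}$ in the Lie algebra. Let $(\gamma_i)$ be the basis dual to $(\varpi_L^i)$ for the trace to $L_0$. With $\tau=\sigma|_{L_0}$ we have
\begin{equation}\label{eq:log}
e_\beta=\sum_{i,j}\sigma(\gamma_i)\,p^{-j}\,b_{i,\tau\varphi^{-j}}^{p^j}.
\end{equation}
By Euler's formula for the dual basis, the $v(\gamma_i)$ are distinct and differ by less than $1$. They lie in $[-v(\mathfrak d),0]$, where $\mathfrak d$ is the different.

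Choose one coordinate $b_\beta$ of $H_\beta$ for each $\beta\in B$, and put $\mu=\prod b_\beta$. Let $\mathcal B$ be the compact set of weights obtained from $\omega$ by allowing the other coordinates of $H_\beta$, $\beta\in B$, to have any weight in $[\omega_\beta,p^{f+2}\omega_\beta]$. Call such a coordinate \emph{heavy} if its weight is $p^{f+2}\omega_\beta$.

Let $\fa\subset\widetilde\Lambda$ be the annihilator of an element of $M$, and let $\fa_0$ be its image in $\Lambda$. It suffices to show that a power of $\mu$ lies in $\gr_\omega\fa_0$.

\emph{Step 2: for every $\omega'\in\mathcal B$, the ideal $\gr_{\omega'}\fa_0$ contains a monomial in the non-heavy coordinates of the $H_\beta$, $\beta\in B$.} Order monomials by degree in $t$, then by $\omega'$, then lexicographically. Take a standard basis $(\lambda_i)$ of $\fa$. In \eqref{eq:val}, applied to $\omega'$, fix a small $\eta$ and then let $\epsilon$ tend to $0$. The symbol of $\lambda_i$ is then the part of its reduction of least $t$-degree and, within that, of least $\omega'$-weight. So Lemma \ref{lem:std} applies.

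We use the inequality $u\geq\log_pu$ for $u>0$. It gives $v(\log h)\geq\log_p\epsilon$ for $h\in H$, whence
\begin{equation}\label{eq:low}
v(e_{ij})\geq\log_p\epsilon-v(\mathfrak d).
\end{equation}
Let $\beta\in B$. The valuations of the terms of \eqref{eq:log} are affine functions of $\epsilon$ with distinct constant terms. Hence, outside a countable set of $\epsilon$, a single term has least valuation. The coordinate $b_\beta=b_{i,\tau'}$ occurs for some $j$ with $p^{-f}<\epsilon\omega_\beta p^j\le1$. Therefore
\begin{equation}\label{eq:up}
v(e_\beta)\le v(\gamma_i)+\log_p(\epsilon\omega_\beta)+f+1.
\end{equation}
A term involving a heavy coordinate has valuation at least $v(\gamma_{i'})+\log_p(\epsilon\omega_\beta)+f+2$, which is larger. So the symbol of $e_\beta$ is a scalar times a power of a non-heavy coordinate.

The generators of $\mathcal I$ are the top degree parts of central elements of the enveloping algebra. By Definition \ref{def:qs}(a) and flatness, $D(\Z_p^g\times H,E)\fa$ contains an element
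\[\widetilde F=\sum_\nu c_\nu\,p^{-\ell\cdot\nu}e^\nu+F',\]
where $F'$ has degree less than $\deg F$ in the $e_{ij}$ and has coefficients in $D(\Z_p^g,E)$. By \eqref{eq:low} and \eqref{eq:up}, the term $\nu_0$ dominates the sum once $s$ exceeds a bound depending only on $F$, $L$ and $q$. It also dominates $F'$ when $\epsilon$ is small, because $\log_p\epsilon\to-\infty$ while $\eta$ is fixed.

Approximate $\widetilde F$ by elements of $\fa[1/p]$. We find in $\gr\fa$ a power of $\overline\varpi$ times a monomial of the required kind. Express it in terms of the symbols of the $\lambda_i$, and put $\overline\varpi=1$ and $t=0$. This proves the claim of Step 2.

\emph{Step 3.} Let $\mathcal B'$ be the set of $\omega'\in\mathcal B$ such that no power of $\mu$ lies in $\gr_{\omega'}\fa_0$. It is closed, since an element whose symbol is a monomial keeps that symbol for nearby weights. Suppose it is nonempty, and choose $\omega'\in\mathcal B'$ with the largest sum of values.

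The ideal $\gr_{\omega'}\fa_0$ has a zero $\xi$ over $\overline\F$ with $\mu(\xi)\neq0$. By Step 2, some non-heavy coordinate $b$ of some $H_\beta$, $\beta\in B$, vanishes at $\xi$. Necessarily $b\neq b_\beta$. Order monomials by $\omega'$, then by degree in $b$, then lexicographically, and take a standard basis of $\fa_0$.

Now increase the weight of $b$ slightly. Each new symbol of a basis element is the part of the old symbol of least degree in $b$. It still vanishes at $\xi$, because $b(\xi)=0$. By Lemma \ref{lem:std} the new weight lies in $\mathcal B'$, a contradiction. Thus $\mathcal B'$ is empty, and in particular $\omega\notin\mathcal B'$.
\end{proof}

\section{Nilpotent matrices and graded modules}\label{sec:alg}

In this section and the next, fix $P=P_I$ and put $r=|I|$. Let $N$ be the unipotent radical of $P$, let $\overline N$ be its opposite, and let $\overline\Phi$ be the set of roots of $\overline N$.

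A \emph{block root} is a pair $\alpha=(a,a')$ of blocks with $a<a'$. It defines a subgroup $N_\alpha\subset N$. We order block roots by inclusion of the intervals $[a,a']$; the minimal ones correspond to the elements of $I$. An antichain $\Sigma$ is \emph{covering} if every minimal block root lies below an element of $\Sigma$.

Fix a covering antichain $\Sigma$. We also regard $\alpha=(a,a')\in\Sigma$ as the root formed by the first index of the block $a$ and the last index of the block $a'$. The elements of $\Sigma$ have distinct left endpoints. So they are linearly independent, both as roots and as block roots.

\subsection{Equations of the nilpotent cone}

\begin{lemma}\label{lem:y}
Given a family of intervals $[i,j]\subset[1,n]$ with $i<j$, none contained in another, there are integers $y_1>\dots>y_n$ such that $y_i-y_j$ takes the same value $c_0$ on all of them.
\end{lemma}

\begin{proof}
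Linear interpolation gives an increasing homeomorphism of $\mathbb R$ without fixed points which sends each left endpoint to the corresponding right endpoint. It is conjugate to a translation, and this gives a real solution. The conditions are linear over $\Q$ and homogeneous, so there is an integral solution.
\end{proof}

Put $\theta=\sum_{\alpha\in\Sigma}E_\alpha$, and let $\overline{\mathfrak n}$ be the span of the $E_\beta$, $\beta\in\overline\Phi$, over $\overline\Q$.

\begin{lemma}\label{lem:codim}
The nilpotent matrices have codimension at least $r$ in $\theta+\overline{\mathfrak n}$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:y} to the roots in $\Sigma$. Multiplying the $(i,j)$ entry by $z^{c_0-y_i+y_j}$ preserves nilpotence and contracts $\theta+\overline{\mathfrak n}$ to $\theta$ as $z\to0$. So every component of the nilpotent locus contains $\theta$, and it suffices to prove the bound on a subspace through $\theta$. We may therefore delete the indices which are neither first nor last in their block.

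Let $U$ be the lower triangular unipotent group and $\mathfrak u$ its Lie algebra. Now $\dim\mathfrak u-\dim\overline{\mathfrak n}=n-1-r$, and for every $k<n$ there is $(i,j)\in\Sigma$ with $i\le k<j$. We must show that the nilpotent locus of $\theta+\mathfrak u$ has dimension at most $\dim U-(n-1)$.

Let $Z$ be the set of $u\in U$ such that $u^{-1}\theta u$ has zero diagonal. By the Bruhat decomposition, every nilpotent $x$ satisfies $u^{-1}xu\in{}^w\mathfrak u$ for some $u\in U$ and some permutation $w$. Fix $w$ and consider these pairs $(u,x)$ with $x\in\theta+\mathfrak u$. The first projection has image in $Z$ and fibres of dimension $\dim(\mathfrak u\cap{}^w\mathfrak u)$. The group $U\cap{}^wU$ acts freely on the fibres of the second projection. So it is enough to show that $Z$ has codimension at least $n-1$.

Let $\theta_u$ be the strictly upper triangular part of $u^{-1}\theta u$. The $\theta_u$ form a coadjoint orbit $O$ of $U$. For general $u$, all the entries $(k,k+1)$ of $\theta_u$ are nonzero, because the corresponding upper right corner of $\theta$ is nonzero.

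Let $u\in Z$, and let $T'$ be the stabilizer of $\theta_u$ in the diagonal torus of $\mathrm{PGL}_n$. There are finitely many possibilities for $T'$. The torus $T'$ preserves $O$ and acts faithfully on it, so $O^{T'}$ is smooth of codimension at least $\dim T'$. The same is true of its preimage $U'\subset U$.

If the entry $(i,j)$ of $\theta_u$ is nonzero, then $E_{ji}$ commutes with $T'$, so right translation along $E_{ji}$ preserves $U'$. In this direction, the derivative of the diagonal of $u^{-1}\theta u$ is a nonzero multiple of $E_{ii}-E_{jj}$. These vectors span a space of dimension $n-1-\dim T'$. Hence $Z\cap U'$ has codimension at least $n-1$ in $U$ at the point $u$.
\end{proof}

\begin{lemma}\label{lem:w}
There is an integer matrix $w$, vanishing on $\Sigma$, with the following property. Let $B'\subset\overline\Phi$ omit fewer than $r$ roots. Then $\mathcal I$ contains a homogeneous eigenvector $F$ of the diagonal torus, with integer coefficients, which has a unique monomial of largest $w$-weight, and this monomial involves only the variables indexed by $\Sigma\cup B'$.
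\end{lemma}

\begin{proof}
Restrict $\mathcal I$ to $\theta+\overline{\mathfrak n}$. Choose positive integers $w_\beta$, $\beta\in\overline\Phi$, for which the initial ideal is monomial. It has height at least $r$ by Lemma \ref{lem:codim}, so it contains a monomial in the variables of $B'$.

Take $F\in\mathcal I$ whose restriction has this initial term. Keep only the eigencomponents of $F$ whose character is congruent modulo $\Z\Sigma$ to that of the monomial. Multiply them by monomials in the $x_\alpha$, $\alpha\in\Sigma$, so that $F$ becomes an eigenvector. Since $\Sigma$ is linearly independent, distinct monomials of $F$ in the variables of $\Sigma\cup\overline\Phi$ now have distinct restrictions. So one of them has strictly largest weight. Replace $F$ by the homogeneous component containing it, and clear denominators. Finally, take $w$ very negative on all the remaining variables.
\end{proof}

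\subsection{A complex of graded modules}

Let $S=\F[X,Y]$ be the polynomial ring in variables $X_{\alpha,i}$ and $Y_{\beta,i}$, where $\alpha\in\Sigma$, $\beta\in\overline\Phi$ and $1\le i\le d$. Let $\fm$ be the ideal generated by all the variables. For an integer $q\geq1$ put
\[A=\F[X]/(X_{\alpha,i}^q),\qquad \fx=\prod_{\alpha\in\Sigma}(X_{\alpha,1},\dots,X_{\alpha,d}).\]
Call a squarefree monomial \emph{good} if it contains some $X_{\alpha,i}$ for every $\alpha$, and some $Y_{\beta,i}$ for all but fewer than $r$ of the $\beta$.

Fix $\alpha_0\in\Sigma$. Grade $S$ by $\Z^\Sigma$, with $X_{\alpha,i}$ in degree $\alpha$ and every $Y_{\beta,i}$ in degree $\alpha_0$. Let
\[\Delta=\Big\{\omega\in\mathbb R_{\geq0}^\Sigma:\sum\omega_\alpha=1\Big\},\qquad\Delta_q=\{\omega\in\Delta:\max\omega\le q\min\omega\}.\]
For a simplex $\fc\subset\Delta$ and a graded module $V$, let $V_\fc$ be the sum of the $V_u$ such that $\omega\cdot u\geq0$ for all $\omega\in\fc$. This is an exact functor.

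If $\mu$ is good and $\fc$ is a rational simplex in the interior of $\Delta$, put
\[W(\mu,\fc)=S[1/\mu]_\fc\big/x^qS[1/\mu]_\fc,\]
where $x$ is a variable $X_{\alpha_0,i}$ dividing $\mu$. This module is killed by a power of $\fm$.

\begin{proposition}\label{prop:ca}
Cover $\Delta_q$ by open subsets of the interior of $\Delta$. For large $k$, the projection $A[Y]/\fm^k\to A$ factors in $D^b(S/\fm^k)$ through an object $\cT$, and there is a triangle $\cT'\to\cT\to\cT''$ such that:
\begin{enumerate}
\item[(i)] $\cT'\to A$ factors through an object of $D^{\geq rd}$;
\item[(ii)] $\cT''$ is a successive extension of at most $c_1$ objects $W[i]$ with $|i|\le c_1$. Each $W$ is either killed by $\fx$, or is a finite sum of modules $W(\mu,\fc)$ with $\fc$ contained in a member of the cover.
\end{enumerate}
The constant $c_1$ depends only on $n$ and $d$.
\end{proposition}

\begin{proof}
The functor $\varinjlim_kD^b(S/\fm^k)\to D^b(S)$ is an equivalence onto the complexes whose cohomology is killed by a power of $\fm$. By d\'evissage, this amounts to saying that $\mathrm{Tor}_i^S(\F,\F)\to(\mathrm{Tor}_i^{S/\fm^k}(\F,\F))_k$ is an isomorphism of pro-objects. That reduces to the case of one variable, where it is immediate. So we may work in $D^b(S)$.

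Let $\mathcal Q$ be the tensor product over $\alpha$ of the \v{C}ech complexes of $\mathrm{Spec}\,\F[X_{\alpha,1},\dots,X_{\alpha,d}]\smallsetminus\{0\}$. For a bounded complex $V$ of graded $\F[Y]$-modules, consider
\[\cT^0(V)=(\F[X]\otimes V)_\Delta\otimes^{\mathbf L}_{\F[X]}A\longrightarrow\cT(V)=(\mathcal Q\otimes V)_\Delta\otimes^{\mathbf L}_{\F[X]}A.\]
The cohomology of the cone of $\F[X]\to\mathcal Q$ lies in degrees of $\Z^\Sigma$ having a negative entry. Hence this map is an isomorphism if $V$ vanishes in positive graded degrees. On each summand of each term of $(\mathcal Q\otimes V)_\Delta$, the operators $Y_{\beta,j}$ are multiples of some $X_{\alpha_0,i}$. So the cohomology of $\cT(V)$ is killed by a power of $\fm$.

Put $\cT=\cT(\F[Y])$. We have maps
\[A[Y]=\cT^0(\F[Y])\to\cT\to\cT(\F)\cong A.\]
The first factors through $A[Y]/\fm^k$ for large $k$, since $\cT$ has $\fm$-power torsion cohomology.

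Consider the locus in $\mathrm{Spec}\,\F[Y]$ where at least $r$ of the vectors $(Y_{\beta,i})_i$ vanish. It has codimension $rd$. Let $V_1\to\F[Y]$ be the \v{C}ech complex computing local cohomology along it, formed with the squarefree monomial generators of its ideal. Then $V_1\in D^{\geq rd}$. Put $\cT'=\cT(V_1)$.

Let $V_2$ be the quotient of $V_1$ by its part of positive graded degree. The map $\cT'\to A$ factors as
\[\cT(V_1)\to\cT(V_2)\cong\cT^0(V_2)\to(A\otimes V_2)_\Delta\to A.\]
The complex $(A\otimes V_2)_\Delta$ lies in $D^{\geq rd}$ and is killed by a power of $\fm$. This proves (i).

The cone $\cT''$ is built from a bounded number of objects $S[1/\mu]_\Delta\otimes^{\mathbf L}A$ with $\mu$ good. Choose a rational triangulation of $\Delta$ so fine that each simplex lies in a member of the cover or in a set $\{\omega_\alpha>q\omega_{\alpha'}\}$. For any graded module $V$ there is an exact sequence
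\[0\to V_\Delta\to\bigoplus_{\mathrm{codim}\,\fc=0}V_\fc\to\bigoplus_{\mathrm{codim}\,\fc=1}V_\fc\to\cdots,\]
where $\fc$ runs over the simplices not contained in $\partial\Delta$. Indeed, in degree $u$ the sums compute the homology of the pair $(\Delta,\partial\Delta)\cap\{\omega\cdot u\geq0\}$. Unless $u\geq0$, the two members of this pair are both empty or both contractible. The sequence has length at most $|\Sigma|$, however fine the triangulation is.

It remains to consider the Koszul complex $S[1/\mu]_\fc\otimes^{\mathbf L}A$. If $\fc$ lies in a member of the cover, it is quasi-isomorphic to a Koszul complex on $W(\mu,\fc)$. If $\omega_\alpha>q\omega_{\alpha'}$ on $\fc$, then every $X_{\alpha,i}$ is a multiple of some $X_{\alpha',j}^q$ in $S[1/\mu]_\fc$. In that case the cohomology is killed by $\fx$. This proves (ii).
\end{proof}

\section{The right adjoint of induction}\label{sec:adj}

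\subsection{A uniform bound}

Let $\ell$ be $s$-deep with $p^s>4q$. On each $H_{ij}$ we now use coordinates $h-1$, where $h$ runs through a $\Z_p$-basis. The $p^m$-th powers of these are coordinates on $\Lambda_m=\F[\![H_m]\!]$. We label the coordinates of $H_\alpha$ for $\alpha\in\Sigma$, and of $H_\beta$ for $\beta\in\overline\Phi$, by the variables of $S$.

For $m\geq k$ we have $H_m/H_{m+k}\cong p^m\mathfrak h/p^{m+k}\mathfrak h$. Projection to the entries in $\Sigma\cup\overline\Phi$ therefore gives a homomorphism
\[\chi:\Lambda_m\to S/\fm^k.\]
It sends $b^{p^m}$ to the label of $b$, or to $0$ if $b$ has no label.

A point $\omega$ near $\Delta_q$ defines a weight on $\Lambda$: it is $\omega_\alpha$ on the coordinates of $H_\alpha$, and $\omega_{\alpha_0}$ on all the others.

\begin{lemma}\label{lem:unif}
Let $\omega\in\Delta_q$ and $j\geq0$. Let $M$ be a finitely generated $\Lambda$-module on which the good monomial $\mu$ is $\omega$-nilpotent. Then $\omega$ has a neighbourhood with the following property. If $\fc$ is a rational simplex in it, $\fm^k$ kills $W(\mu,\fc)$, and $m$ is large, then $\fx^{(j+1)(n^2d+1)}$ kills $\Ext^j_{\Lambda_m}(M,W(\mu,\fc))$.
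\end{lemma}

\begin{proof}
The module $M$ is a quotient of a finite sum of modules $\Lambda/\Lambda\lambda$, where the symbol of $\lambda$ is a power $\mu^e$. The kernel satisfies the same hypothesis as $M$. By induction on $j$, it suffices to show that $\fx^c$, with $c=n^2d+1$, kills the Ext groups of $\Lambda/\Lambda\lambda$. These are the kernel and cokernel of $\lambda$ on
\[V=\Lambda\otimes_{\Lambda_m}W(\mu,\fc).\]
Choose the neighbourhood so that $\lambda$ has symbol $\mu^e$ throughout it. Take $p^m\geq\deg\mu^e$.

The space $V$ has a basis $b^\gamma\otimes w$, where $0\le\gamma_i<p^m$ and $w$ is a monomial which is nonzero in $W(\mu,\fc)$. Identify this vector with the Laurent monomial $b^\gamma w^{p^m}$. Each vertex $\omega'$ of $\fc$ assigns it a weight, to which $b^\gamma$ contributes between $0$ and $(c-1)p^m$. The operator $\lambda$ is the sum of multiplication by $\mu^e$, where some products vanish, and of terms which raise all these weights by strictly more. A monomial in $\fx^c$ raises all of them by at least $cp^m$.

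Consider a basis vector whose weights are all at least $cp^m$. Its quotient by $\mu^e$ has weights at least $(c-1)p^m$, so it is again a basis vector. Modulo $\lambda V$, the given vector is therefore a combination of basis vectors of strictly larger weights. The weights are discrete, and a monomial whose weights are all large enough vanishes in $V$. So repeating this step gives $\fx^cV\subset\lambda V$.

Now suppose $\lambda\xi=0$, and fix a vertex $\omega'$. The monomials of $\xi$ of least weight must vanish after multiplication by $\mu^e$. So every monomial of $\xi$ has weight at least $p^mq\omega'_{\alpha_0}-p^m$. After multiplication by a monomial of $\fx^c$, the factor $w$ has weight at least $q\omega'_{\alpha_0}$ at every vertex, so it is divisible by $x^q$. Hence $\fx^c\xi=0$.
\end{proof}

\subsection{Approximation by open subgroups}

The functor $\Ind_P^G$, on all smooth representations of $P$, is exact and commutes with sums. Let $\cR_P$ be the derived functor of its right adjoint. For an open subgroup $Q\subset P$ we have
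\begin{equation}\label{eq:adj}
H^j(Q,\cR_P\pi)=\Ext^j_G(\cInd_Q^G\F,\pi).
\end{equation}

An upper set $\Psi$ of block roots defines a closed normal subgroup $N_\Psi$ of $P$. Let $\cR_\Psi\in D^{\geq0}(P/N_\Psi)$ be the derived $N_\Psi$-invariants of $\cR_P\pi$. Then $H^j(\cR_\Psi)$ is the direct limit of the groups \eqref{eq:adj} over open subgroups $Q\supset N_\Psi$.

Suppose that $\Psi$ contains no minimal block root. Then the maximal elements of its complement form a covering antichain $\Sigma$. The groups $N_\alpha$, $\alpha\in\Sigma$, are central in $N/N_\Psi$.

\begin{proposition}\label{prop:kill}
Let $\pi$ be quasi-simple, let $\Psi$ and $\Sigma$ be as above, and let $j<rd$. Then $\prod_{\alpha\in\Sigma}(u_\alpha-1)$ kills $H^j(\cR_\Psi)$ for all $u_\alpha\in N_\alpha$.
\end{proposition}

\begin{proof}
Identify $\F[\![X]\!]$ with the Iwasawa algebra of $\prod_\alpha U_\alpha(\cO_L)$. We first show that a fixed power of $\fx$ kills $H^j(\cR_\Psi)$. Let $a\geq1$ and $q=p^a$. It suffices to treat the classes coming from $N_\Psi(P\cap K_a)$, with an exponent independent of $a$.

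\emph{Step 1: the lattice.} Choose $z\in\Z^n$ strictly decreasing on each block, with $z_i=z_{i'}$ for $(i,i')\in\Sigma$. This is possible because the block roots in $\Sigma$ are independent. With $w$ as in Lemma \ref{lem:w}, put
\[\ell_{ii'}=\ell_0+sw_{ii'}+a'(z_{i'}-z_i).\]
We choose $s$, then $a'$, then $\ell_0$ large. Then $\ell_\alpha=\ell_0$ for $\alpha\in\Sigma$, and $\ell_\beta\geq\ell_0+a$ for the other roots $\beta$ of $N_\alpha$.

The polynomials of Lemma \ref{lem:w} are homogeneous eigenvectors. So only the term $sw$ distinguishes between the monomials of one of them. By Proposition \ref{prop:nil}, every good monomial is $\omega$-nilpotent on $\pi^\vee$ for every $\omega\in\Delta_q$.

Apply Lemma \ref{lem:unif} to all good monomials and all degrees up to $rd+c_1$. This gives an open cover of $\Delta_q$. Choose $k$ as in Proposition \ref{prop:ca}, with $\fm^kA=0$. Finally choose $b\geq\max(a,k)$ such that $K_b$ normalizes every $H_m$ and centralizes every $H_m/H_{m+k}$.

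\emph{Step 2: the subgroups.} Apply Lemma \ref{lem:y} to the block roots in $\Sigma$. We get $y=\mathrm{diag}(p^{-y_i})$, scalar on each block. For large $\nu$ put $m=c_0\nu-\ell_0$ and
\[H^{(\nu)}=y^\nu H_my^{-\nu},\qquad P^{(\nu)}=(P\cap K_b)\cdot y^\nu(N_\Psi\cap K_b)y^{-\nu},\qquad J_\nu=H^{(\nu)}P^{(\nu)}.\]
The group $P^{(\nu)}$ lies in $y^\nu K_by^{-\nu}$, so $J_\nu$ is a compact open subgroup in which $H^{(\nu)}$ is normal.

The entries of an element of $P^{(\nu)}$ vanish on $\overline\Phi$ and are divisible by $p^b$ on $\Sigma$. By this and the choice of $b$, the homomorphism $\chi$, transported to $H^{(\nu)}$, extends to $J_\nu$ so as to be trivial on $P^{(\nu)}$. Thus every $S/\fm^k$-module becomes a representation of $J_\nu$.

The level of $H^{(\nu)}$ at the entry $(i,i')$ is $\ell_{ii'}-\ell_0+\nu(c_0-y_i+y_{i'})$. It is independent of $\nu$ on the blocks $N_\alpha$, $\alpha\in\Sigma$, and it is $0$ at the roots in $\Sigma$. It tends to infinity at all entries outside these blocks and $N_\Psi$.

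Write $J_\nu=\overline N_\nu Q_\nu$, with $\overline N_\nu\subset\overline N$ and $Q_\nu\subset P$. The $\overline N_\nu$ decrease to $1$. The group $Q=N_\Psi Q_\nu$ is independent of large $\nu$, and each of its compact subsets lies in $Q_\nu$ for large $\nu$. Passing to a subsequence, we may assume that the $Q_\nu$ increase.

The entries in $\Sigma$ define a surjection $Q\to(\cO_L/q)^\Sigma$. The group algebra of the target is $A$, compatibly with $\chi$. The kernel $Q^0$ is open and lies between $N_\Psi$ and $N_\Psi(P\cap K_a)$. By \eqref{eq:adj}, it suffices to bound the power of $\fx$ which kills
\begin{equation}\label{eq:ext}
H^j(Q^0,\cR_P\pi)=\Ext^j_G(\cInd_Q^GA^\vee,\pi).
\end{equation}

\emph{Step 3: the limit.} Summation over cosets gives $\cInd_Q^GA^\vee=\varinjlim\cInd_{Q_\nu}^GA^\vee$. The term $\cInd_{Q_\nu}^GA^\vee$ is the union, over $\nu'\geq\nu$, of the compact inductions from $J_\nu\cap J_{\nu'}=\overline N_{\nu'}Q_\nu$. Passing to the diagonal, we get $\cInd_Q^GA^\vee=\varinjlim\cInd_{J_\nu}^GA^\vee$.

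Put $\mathbb E_\nu=\RHom_{\F[\![J_\nu]\!]}(\pi^\vee,-)$, a left $t$-exact functor on $D^b(S/\fm^k)$. The spaces $\Ext^*_{J_\nu}(A^\vee,\pi)=H^*\mathbb E_\nu(A)$ are finite dimensional in each degree. So \eqref{eq:ext} equals $\varprojlim H^j\mathbb E_\nu(A)$.

The projection $A[Y]/\fm^k\to A$ has a $Q_\nu$-equivariant section. By Frobenius reciprocity, $A^\vee\to\Ind_{Q_\nu}^{J_\nu}A^\vee$ therefore factors through $(A[Y]/\fm^k)^\vee$. Hence the $\nu$-th projection of \eqref{eq:ext} factors through
\[H^j\mathbb E_\nu(A[Y]/\fm^k)\to H^j\mathbb E_\nu(\cT)\to H^j\mathbb E_\nu(A).\]
Apply Lemma \ref{lem:unif}, the Hochschild-Serre spectral sequence for $H^{(\nu)}\subset J_\nu$, and Proposition \ref{prop:ca}(ii). They show that for large $\nu$ the group $H^j\mathbb E_\nu(\cT'')$ is killed by $\fx^c$, where $c$ depends only on $n$ and $d$. By Proposition \ref{prop:ca}(i), the map $H^j\mathbb E_\nu(\cT')\to H^j\mathbb E_\nu(A)$ is zero. So $\fx^c$ kills \eqref{eq:ext}, and hence it kills $H^j(\cR_\Psi)$.

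\emph{Step 4: conclusion.} In particular, $\prod(u_\alpha^{p^c}-1)$ kills $H^j(\cR_\Psi)$ for $u_\alpha\in U_\alpha(\cO_L)$. Conjugating by powers of $y$, we see that $\prod(u_\alpha-1)$ kills it for all $u_\alpha\in U_\alpha$.

Let $\mathfrak b\subset\F[\prod N_\alpha]$ be the ideal generated by the conjugates of these products under the Levi subgroup. It kills $H^j(\cR_\Psi)$. The group algebra is perfect and the set of generators is closed under $p$-th roots, so $\mathfrak b$ is radical.

Let $\mathfrak p\supset\mathfrak b$ be prime, and let $V_\alpha$ be the largest $L$-subspace of $N_\alpha$ contained in $1+\mathfrak p$. Every element $g$ of the Levi subgroup satisfies $gU_\alpha g^{-1}\subset V_\alpha$ for some $\alpha$. The Levi subgroup is irreducible in the Zariski topology, so a single $\alpha$ works for all $g$. For this $\alpha$ we have $V_\alpha=N_\alpha$. Thus the products in the statement lie in every such $\mathfrak p$, and hence in $\mathfrak b$.
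\end{proof}

\subsection{Degenerate representations}

Call a smooth representation of $P$ \emph{degenerate} if it has a finite filtration such that each graded piece is trivial under some $N_k$, $k\in I$. These representations form a Serre subcategory.

\begin{lemma}\label{lem:deg}
Let $\alpha\in\Sigma$. The derived functors of $N_\alpha$-invariants on smooth representations of $P/N_\Psi$ preserve degeneracy.
\end{lemma}

\begin{proof}
Let $N'$ be the image of $N_k$ in $P/N_\Psi$, and let $V$ be trivial under $N'$. Let $u\in N'$. The $i$-th derived functor of $V$ is $\varinjlim H^i(N_\alpha P_0,V)$, where $P_0$ runs over the compact open subgroups normalized by $u$.

The compact group $N'\cap P_0$ is normal in $N_\alpha P_0$. The element $u$ acts trivially on this subgroup, on the quotient by it, and on $V$. By Hochschild-Serre, $(u-1)^{i+1}$ acts by zero. The exponent does not depend on $u$ and $N'$ is $p$-divisible. So $N'$ acts trivially.
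\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
We show that $H^j(\cR_\Psi)$ is degenerate for every upper set $\Psi$ and every $j<rd$. The theorem is the case $\Psi=\emptyset$. We use descending induction on $\Psi$, and then induction on $j$. If $\Psi$ contains a minimal block root, then $N_\Psi$ contains some $N_k$ and there is nothing to prove.

Otherwise put $V=H^j(\cR_\Psi)$ and let $\alpha\in\Sigma$. The derived $N_\alpha$-invariants of $\cR_\Psi$ are $\cR_{\Psi\cup\{\alpha\}}$. The corresponding spectral sequence, Lemma \ref{lem:deg} and the two induction hypotheses show that $V^{N_\alpha}$ is degenerate. By Lemma \ref{lem:deg} again, $(V/V')^{N_\alpha}$ is degenerate for every degenerate $V'\subset V$.

Start from $V'=0$ and adjoin these invariants for each $\alpha\in\Sigma$ in turn. By Proposition \ref{prop:kill} we arrive at $V$.
\end{proof}

\section{The Lubin-Tate tower and the Tits building}\label{sec:geo}

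In this section $R$ is a finite quotient of $\cO$, and $\pi$ is an admissible smooth $R[G]$-module. We work on the v-sites of small v-stacks over $*=\mathrm{Spd}\,\C_p$, as in \cite{Dia}, and we trivialize Tate twists. Direct images on these sites commute with arbitrary base change. For a closed substack $Z$ with open complement $j$, put $R_Z=R/j_!R$.

\subsection{Preliminaries}

The Lubin-Tate space $\mathcal M_\infty$ parametrizes injections $\cO^n\to\cO(1/n)$ on the Fargues-Fontaine curve whose cokernel is a line bundle $\mathcal L$ on the distinguished divisor (\cite{SW}, \cite{FS}). Restriction to that divisor gives exact sequences
\[0\to\mathcal L\to L^n\otimes_L\cO\to\mathcal V\to0,\qquad0\to\mathcal V\to W\otimes\cO\to\mathcal L\to0,\]
where $W$ is the $n$-dimensional representation of $D^\times$ over $\C_p$.

The second sequence makes $\mathcal M_\infty$ a $G$-torsor over the space $\bP$ of hyperplanes in $W$. The first makes it a $D^\times$-torsor over Drinfeld's space $\Omega$, the complement of the rational hyperplanes in the space $\bP'$ of lines in $\C_p^n$. Thus
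\[\mathcal Y:=[\bP/D^\times]=[\Omega/G]\subset\mathcal X:=[\bP'/G].\]
Write $u:\mathcal Y\to[*/D^\times]$ and $h:\mathcal X\to[*/G]$ for the structure maps. The restriction $\cF$ of $h^*\pi$ to $\mathcal Y$ is Scholze's sheaf. (The other common convention differs by inverse transpose, which preserves $C^\bullet$.) On $\mathcal Y$, the bundle $\mathcal Hom(\mathcal V,\mathcal L)$ is both the tangent bundle of $\bP$ and the cotangent bundle of $\bP'$.

We need three standard facts.

First, the bounded derived category of smooth $R[G]$-modules embeds fully faithfully in that of $[*/G]$; compare \cite{HM}. Indeed, for a compact open subgroup $K$, the Ext groups from $\cInd_K^GR$ are continuous cohomology of $K$ on both sides. Every smooth module has a left resolution by sums of such modules.

Second, a vector bundle of rank $m$ on a small v-stack has a top Chern class in $H^{2m}(-,R)$. It is pulled back from the analytification of the simplicial classifying scheme of $\GL_m$. It is functorial and agrees with the usual class for algebraic bundles. It vanishes if the bundle has a nowhere vanishing section, since the structure group then reduces to the stabilizer of a vector.

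Third, for $\cF_\pi$ or a constant sheaf on projective space, the higher direct images to $*$ are the constant sheaves given by \'etale cohomology over $\C_p$. In particular they vanish in degrees above $2n-2$. To see this, pull back to a strictly totally disconnected base. By \cite[\S14]{Dia} we may use \'etale cohomology there and compute stalks, which are cohomology groups over the spaces $\mathrm{Spa}(C,C^+)$. The sheaf is constant on every strict localization, so we may take $C^+=\cO_C$. The result is then independent of $C$ by \cite[Thms.~1.1 and 3.2]{Sch} and d\'evissage.

\subsection{The Euler class}

Let $\mathbf e\in H^{2n-2}(\mathcal X,R)$ be the top Chern class of the cotangent bundle of $\bP'$.

\begin{lemma}\label{lem:euler}
The map $\mathbf e:\cF\to\cF[2n-2]$ factors through $u^*Ru_*\cF[2n-2]$, naturally in $\pi$.
\end{lemma}

\begin{proof}
Let $p_1,p_2$ be the projections from $[(\bP\times\bP)/D^\times]$ to $\mathcal Y$, and let $\delta$ be the diagonal. The bundle $\mathcal Hom(p_1^*\mathcal V,p_2^*\mathcal L)$ has a canonical section, which vanishes exactly on the diagonal. So its top Chern class factors through a map $\delta_*R\to R[2n-2]$. The restriction of this class to the diagonal is $\mathbf e$.

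The sheaf $p_2^*\cF$ is locally constant in the v-topology. A closed generalizing subspace of a strictly totally disconnected space is again strictly totally disconnected. It follows that $\delta_*R\otimes p_2^*\cF=R\delta_*\cF$. We obtain maps
\[R\delta_*\cF\to p_2^*\cF[2n-2]\to R\delta_*\cF[2n-2]\]
whose composite is $R\delta_*(\mathbf e)$. Now apply $Rp_{1*}$ and base change.
\end{proof}

\begin{proposition}\label{prop:tits}
Let $\phi$ be an endomorphism of $\pi$ with $\cS^i(\phi)=0$ for all $i$. Then $n\phi^{2n-1}$ factors through $\pi\to\pi\otimes C^\bullet$ in the derived category of smooth $R[G]$-modules.
\end{proposition}

\begin{proof}
The map $\phi$ kills the cohomology sheaves of $Ru_*\cF$, which lie in $2n-1$ consecutive degrees. So $\psi=\phi^{2n-1}$ is zero on $Ru_*\cF$. By Lemma \ref{lem:euler}, the map $\psi\mathbf e:h^*\pi\to h^*\pi[2n-2]$ vanishes on $\mathcal Y$. It therefore factors through $h^*\pi\otimes R_Z$, where $Z=\mathcal X\smallsetminus\mathcal Y$.

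Let $h_I:[(\bP'\times G/P_I)/G]\to\mathcal X$ be the projection. Let $Z_I$ be the closed substack of its source where the line lies in the smallest member of the flag. The sheaves $\bigoplus_{|I|=j+1}h_{I*}R_{Z_I}$ form a quotient complex of $h^*(R\otimes C^\bullet)$. This is Orlik's complex.

Its stalk at a point $x$ is the complex of locally constant cochains on the poset of proper rational subspaces containing $x$. This poset is empty if $x\in\Omega$, and it has a least element otherwise. So the complex is a flat resolution of $R_Z$. Consequently $\psi\mathbf e$ factors through $h^*\pi\to h^*(\pi\otimes C^\bullet)$.

By adjunction we obtain
\[\pi\to\pi\otimes C^\bullet\to Rh_*h^*\pi[2n-2]\to R^{2n-2}h_*h^*\pi=\pi.\]
The composite is $\psi$ times the degree of $\mathbf e$, which is $(-1)^{n-1}n$.
\end{proof}

\section{Application to Scholze's functor}\label{sec:app}

\subsection{Negligible representations}

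From now on, admissible $\cO[G]$-modules are understood to be smooth and killed by a power of $\varpi$. Call such a module \emph{negligible} if it has no supersingular irreducible subquotient.

\begin{lemma}\label{lem:negl}
If $V$ is an admissible representation of $P_k/N_k$, then $\Ind_{P_k}^GV$ is negligible.
\end{lemma}

\begin{proof}
Suppose that the supersingular representation $\pi_0$ is a subquotient. Then there is a nonzero map from $\Ind V$ to the injective envelope of $\pi_0$. Since $V$ is artinian, there is a minimal $V_1\subset V$ such that the map is nonzero on $\Ind V_1$. Let $V_2$ be the sum of the proper subrepresentations of $V_1$. The map vanishes on $\Ind V_2$. Hence $V_1/V_2$ is irreducible and $\pi_0$ is a subquotient of $\Ind(V_1/V_2)$, a contradiction.
\end{proof}

We use a theorem of Heyer \cite{Hey}. Derived parabolic induction from $P_k/N_k$, over $\F$, has a left adjoint $\mathrm L(N_k,-)$, and this adjoint preserves bounded complexes with admissible cohomology.

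Let $\mathcal D$ be the category of bounded complexes of smooth $\cO[G]$-modules whose cohomology is admissible and lies in degrees $\le0$, viewed inside the derived category. A \emph{modification} is a map $X'\to X$ in $\mathcal D$ whose cone has negligible cohomology. A composite of modifications is a modification.

\begin{lemma}\label{lem:mod}
Suppose that $\pi$ has a finite filtration with quasi-simple graded pieces, and let $X\in\mathcal D$. Then every map $X\otimes C^\bullet\to\pi$ becomes zero after a modification of $X$.
\end{lemma}

\begin{proof}
Filter $C^\bullet$ by its terms and $\pi$ by the given filtration. We may kill the components one at a time, composing the modifications. So it suffices to treat a map $\Ind_P^G(X|_P)\to\pi[j]$, where $\pi$ is quasi-simple, $P=P_I$ and $j=|I|-1$.

Put $\overline X=\F\otimes^{\mathbf L}_\cO X$. The map corresponds to a map $\overline X\to\cR_P\pi[j]$, which factors through $(\tau^{\le j}\cR_P\pi)[j]$. By Theorem \ref{thm:3} and another d\'evissage, it suffices to kill a $P$-equivariant map $\overline X\to V[i]$, where $V$ is trivial under some $N_k$ with $k\in I$.

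This map corresponds to a $G$-equivariant map $\overline X\to\Ind_{P_k}^G(\Ind_P^{P_k}V)[i]$, and $N_k$ acts trivially on $\Ind_P^{P_k}V$. So it factors through the unit
\[\overline X\to Y:=\Ind_{P_k}^G\mathrm L(N_k,\overline X).\]
The complex $Y$ is bounded, and its cohomology is negligible by Lemma \ref{lem:negl}. Let $X'$ be the truncation in degrees $\le0$ of the fibre of $X\to Y$. Then $X'\to X$ is a modification, and $\overline{X'}\to Y$ is zero by adjunction.
\end{proof}

\subsection{Non-vanishing}

\begin{theorem}\label{thm:main}
Let $\pi$ be an admissible $\cO[G]$-module which has a finite filtration with quasi-simple graded pieces. Let $\phi$ be an endomorphism of $\pi$ with $\cS^i(\phi)=0$ for all $i$. Then the image of $n\phi^{2n-1}$ is negligible.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:tits}, $n\phi^{2n-1}$ factors through $\pi\to\pi\otimes C^\bullet$. By Lemma \ref{lem:mod}, it therefore vanishes on some modification $X'\to\pi$. So its image is a quotient of the cokernel of $H^0(X')\to\pi$, which is negligible.
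\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
If all $\cS^i(\pi)$ vanish, apply Theorem \ref{thm:main} with $\phi=\mathrm{id}$. Since $p\nmid n$, it shows that $\pi$ is negligible, contrary to the hypothesis. The last assertion follows from Remark \ref{rem:qs}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Let $\Pi^0$ be the unit ball. The module $\cS^i(\Pi/\Pi^0)^\vee$ is finitely generated over $\cO[\![\cO_D^\times]\!]$ by \cite{Sch}. After inverting $p$, it is the continuous dual of $\check\cS^i(\Pi)$.

Suppose that all $\check\cS^i(\Pi)$ vanish. Then some $p^a$ kills all $\cS^i(\Pi/\Pi^0)$. Hence $p^{2a}$ kills $\cS^i(\Pi^0/p^t)$ for all $i$ and $t$. By Theorem \ref{thm:main}, the module $np^{2a(2n-1)}(\Pi^0/p^t)$ is negligible for every $t$. For large $t$ it has $\Pi^0/\varpi$ as a quotient, contrary to the hypothesis.
\end{proof}

\end{document}
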